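# On Euler Characteristics of Aspherical Manifolds Related by Maps of Odd Degree

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification:* 57P10, 20F55, 05E45

> **Abstract:** We prove that a map of odd degree cannot increase the absolute value of the Euler characteristic, for closed oriented aspherical manifolds whose fundamental groups embed in right-angled Coxeter groups.
>
> The proof shows that an intersection form over a division ring is anisotropic, and follows this property along a chain of valuations.
>
> As an application, the Charney–Davis number of a flag sphere is monotone under simplicial maps of odd degree.

## Introduction

This paper concerns the Euler characteristic of a closed aspherical manifold of dimension $2r$. Hopf and Thurston predicted its sign. For right-angled Coxeter groups the prediction becomes a statement about the growth series at $1$, or about face numbers of flag spheres [CD]. Gal [G1], [G2] showed that it cannot be derived from real-rootedness. Choi [Ch] recently proved it for all groups that virtually embed in right-angled Artin groups.

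We pass from the sign to the size. For surfaces, Kneser's inequality says that a map of nonzero degree cannot increase $|\chi|$. For hyperbolic manifolds the same follows from the Gromov–Thurston volume inequality. Edmonds [E] asked about maps of degree one between aspherical $4$-manifolds.

We prove that $|\chi(M)|\ge|\chi(N)|$ for every map $M\to N$ of odd degree, in every even dimension, when $\pi_1M$ embeds in a right-angled Coxeter group and $\pi_1N$ virtually does (Corollary 6.2). Even when $M$ is not aspherical, its middle $\ell^2$-Betti number is at least $|\chi(N)|$ (Theorem 6.1).

As an application, we show that a simplicial map of odd degree between flag spheres cannot increase the Charney–Davis number (Theorem 7.1). The Charney–Davis inequality is the case where the target is a cross-polytope. Our proof uses Choi's theorem and does not reprove it.

It is easy to see that the $\ell^2$-classes of $N$ inject into the cohomology of the induced cover of $M$. The difficulty is that they might disappear in the universal cover. We show that only isotropic classes can disappear, and that no nonzero class coming from $N$ is isotropic.

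Section 2 adapts Choi's diagonal argument [Ch, Prop. 4.4] to the middle degree. Anisotropy in characteristic two entered face enumeration with Papadakis and Petrotou [PP]. Reducing isotropic subspaces modulo a valuation is a classical device, going back to Springer.

We do not treat maps of even degree, or the lower entries of the $\gamma$-vector.

## 1. Preliminaries on Division Rings and Forms

A *manifold* is closed and connected. It is either a topological manifold or a finite simplicial complex that is an $\mathbb F_2$-homology manifold. In both cases Poincaré duality holds with local coefficients over $\mathbb Z_{(2)}$.

We abbreviate "residually torsion-free nilpotent" to RTFN. Subgroups of right-angled Artin groups are RTFN, hence bi-orderable. The commutator subgroup of a right-angled Coxeter group embeds in a right-angled Artin group (see [Ch, §2]).

**Definition.** A division ring generated by a group algebra $kH$ is *Hughes-free* if the following holds. Whenever $H_1\le H$ is finitely generated and $H_1/H_0\cong\mathbb Z$ is generated by the image of $t$, the powers of $t$ are linearly independent over the division closure of $kH_0$.

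**Theorem 1.1** [H], [JZ]. *If $H$ is RTFN and $k$ is a field, then $kH$ has a unique Hughes-free division ring. The rank of a matrix over this ring is at least its rank under any homomorphism from $kH$ to a division ring.*

**Theorem 1.2** [Ch, Thms. 1.1 and 3.5, Lemmas 3.1 and 4.1, Prop. 4.5]. *Let $H$ be a subgroup of a right-angled Artin group, and let $D$ be the Hughes-free division ring of $\mathbb F_2H$.*

1. *The map $h\mapsto h^{-1}$ extends to an anti-involution $*$ of $D$.*
2. *For $j>0$ we have $\operatorname{Tor}^{\mathbb F_2H}_j(D,D)=H_j(H;D\otimes D)=0$. Here $H$ acts diagonally on $D\otimes D=D\otimes_{\mathbb F_2}D$. The map $a\otimes b\mapsto a^*b$ identifies $H_0(H;D\otimes D)$ with $D$.*
3. *If $H=\pi_1N$ for an aspherical $2r$-manifold $N$, then $H_j(N;D)$ and $H^j(N;D)$ vanish for $j\ne r$.*

*Moreover, if the fundamental group of an aspherical $2r$-manifold $X$ virtually embeds in a right-angled Artin group, then $b_r^{(2)}(X)=(-1)^r\chi(X)$.*

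**Definition.** Let $Y$ be a $2r$-manifold with orientation character $w$, and let $R$ be a $\mathbb Z_{(2)}$-algebra with an anti-involution. A homomorphism $\rho\colon\pi_1Y\to R^\times$ is *unitary* if $\rho(g)^*\rho(g)=w(g)$ for all $g$.

In that case the cup product and the map $(a,b)\mapsto a^*b$ give pairings of right $R$-modules
$$\lambda\colon H^j(Y;R)\times H^{2r-j}(Y;R)\to R .$$
They are natural in $R$. They are perfect when $R$ is a division ring.

**Definition.** Let $R$ be a division ring. A subspace $L\subset H^r(Y;R)$ is *isotropic* if $\lambda(L,L)=0$. Its *defect* is $\dim H^r(Y;R)-2\dim L$.

In Sections 2–5 we fix an aspherical $2r$-manifold $N$, with $r\ge1$, whose fundamental group $H$ embeds in a right-angled Artin group. The ring $D$ is as in Theorem 1.2, so $\dim H^r(N;D)=|\chi(N)|$.

## 2. Isotropic classes in characteristic two

**Proposition 2.1.** *Let $f\colon Y\to N$ be a map from a $2r$-manifold, and let $z$ be the fundamental class of $Y$ modulo $2$. If $x\in H^r(Y;D)$ satisfies $\lambda(x,x)=0$, then $f_*(x\cap z)=0$ in $H_r(N;D)$.*

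*Proof:* Let $\tau$ interchange the factors of $D\otimes D$. Put $S=\ker(1+\tau)$ and $I=\operatorname{im}(1+\tau)$. There are exact sequences of $H$-modules
$$0\to S\to D\otimes D\to I\to0,\qquad 0\to I\to S\xrightarrow{\psi}D\to0,$$
where $\psi(a\otimes a)=a$.

By Theorem 1.2(2), the first sequence gives $H_j(N;S)\cong H_{j+1}(N;I)$ for $j\ge1$. By Theorem 1.2(3), the second gives $H_j(N;I)\cong H_j(N;S)$ for $j>r$. Applying these alternately until the degree exceeds $2r$, we get
$$H_r(N;S)=0.\tag{2.2}$$

Represent $x$ by a singular cocycle and $z$ by a cycle. Steenrod's products $c_i=x\cup_ix\in C^{2r-i}(Y;D\otimes D)$ satisfy $\delta c_i=(1+\tau)c_{i-1}$. Also $c_r(s)=x(s)\otimes x(s)$ on each $r$-simplex $s$. Put
$$e_i=f_*(c_i\cap z)\in C_i(N;D\otimes D).$$
Then $\partial e_i=(1+\tau)e_{i-1}$. The chain $e_r$ has coefficients in $S$, and $\psi(e_r)=f_*(x\cap z)$. The class of $e_0$ in $H_0(N;D\otimes D)=D$ is $\lambda(x,x)=0$.

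We construct cycles $b_0,\dots,b_r$ such that $b_i-e_i$ has coefficients in $I$. Start with $b_0=e_0$. For $i<r$ the cycle $b_i$ is a boundary $\partial u$. This holds by assumption if $i=0$, and by Theorem 1.2(2) otherwise. Set $b_{i+1}=e_{i+1}+(1+\tau)u$. Then $\partial b_{i+1}=(1+\tau)(e_i+b_i)=0$.

The cycle $b_r$ has coefficients in $S$, and $\psi(b_r)=f_*(x\cap z)$. The claim now follows from (2.2). $\square$

*Note:* Taking for $f$ the identity shows that the form on $H^r(N;D)$ is anisotropic.

**Corollary 2.3.** *If $f\colon Y\to N$ has degree one modulo $2$, then every isotropic subspace $L\subset H^r(Y;D)$ has defect at least $|\chi(N)|$.*

*Proof:* Let $g(x)=f_*(x\cap z)$ and $A=f^*H^r(N;D)$. The composite $g\circ f^*$ is Poincaré duality on $N$. So $\dim A=|\chi(N)|$, and $g$ is injective on $A$.

By Proposition 2.1, $g(L)=0$. Hence $L\cap A=0$, and $\lambda(A,L)=0$ by the projection formula. Thus $A\oplus L$ lies in the annihilator of $L$, which has dimension $\dim H^r(Y;D)-\dim L$. $\square$

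## 3. Specialization of isotropic subspaces

**Definition.** A *valuation ring* is a $\mathbb Z_{(2)}$-algebra $O$ with an anti-involution and a central non-zero-divisor $\pi$, subject to the following conditions:

- $O/\pi O$ is a division ring;
- every nonzero element of $O$ is a unit times a power of $\pi$;
- $\pi^*\in\pi O$.

Then $O[1/\pi]$ is a division ring too.

**Lemma 3.1.** *Let $O$ be a valuation ring and $\rho\colon\pi_1Y\to O^\times$ a unitary homomorphism. Let $L\subset H^r(Y;O[1/\pi])$ be isotropic. Denote by $\tilde L$ its preimage in $H^r(Y;O)$, and by $\bar L$ the image of $\tilde L$ in $H^r(Y;O/\pi O)$. Then $\bar L$ is isotropic and has the same defect as $L$.*

*Proof:* The form vanishes on $\tilde L$, since $O\subset O[1/\pi]$. So it vanishes on $\bar L$.

The cochain complex of $Y$ is homotopy equivalent to a finite complex of finitely generated free modules. Every matrix over $O$ is equivalent to a diagonal one. Hence $H^j(Y;O)$ is the sum of a free module of some rank $\beta_j$ and of $t_j$ nonzero cyclic torsion modules. Moreover,
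$$\dim H^j(Y;O[1/\pi])=\beta_j,\qquad \dim H^j(Y;O/\pi O)=\beta_j+t_j+t_{j+1}.$$

By duality, both dimensions are symmetric under $j\mapsto 2r-j$. Since $t_0=t_{2r+1}=0$, induction gives $t_{j+1}=t_{2r-j}$. In particular $t_r=t_{r+1}$.

The quotient $H^r(Y;O)/\tilde L$ is torsion-free, so $\tilde L$ is a direct summand containing the torsion. Also, $H^r(Y;O)/\pi$ embeds in $H^r(Y;O/\pi O)$. Therefore $\dim\bar L=\dim L+t_r$, while the ambient dimension is $\beta_r+2t_r$. $\square$

## 4. A lift to characteristic zero

Let $\Lambda$ be the ring obtained by adjoining $i=\sqrt{-1}$ to the $2$-adic integers. Put $\pi=1-i$, so that $\Lambda/\pi\Lambda=\mathbb F_2$. We give $\Lambda H$ the **$\Lambda$-linear** anti-involution $h\mapsto h^{-1}$. Thus $i^*=i$.

**Proposition 4.1.** *There is a valuation ring $O\supset\Lambda H$, with uniformizer $\pi$ and with $\Lambda$ central, such that $O/\pi O=D$. Its anti-involution extends that of $\Lambda H$. The division closure of $\mathbb QH$ in $E=O[1/\pi]$ is Hughes-free.*

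*Proof:* Fix a bi-order on $H$. Let $B$ be the inverse limit of the Malcev–Neumann rings $(\Lambda/\pi^m)((H))$. It is $\pi$-adically complete and $\pi$-torsion-free, and $B/\pi B=\mathbb F_2((H))$ is a division ring.

In both $B/\pi B$ and $B[1/\pi]$, the series supported in a given subgroup form a division subring. Series supported in distinct cosets are independent. So the division closure of $\mathbb F_2H$ in $B/\pi B$ is Hughes-free, and hence equals $D$. Likewise the division closure of $\mathbb QH$ in $B[1/\pi]$ is Hughes-free.

Let $P$ be the universal localization of $\Lambda H$ at all square matrices that become invertible over $D$. It is a local ring with residue ring $D$ [Co, Thm. 7.2.7]. Call its maximal ideal $J$. The set of inverted matrices is closed under conjugate transposition, so $P$ has an anti-involution. These matrices are also invertible over $B$. We obtain a homomorphism $P\to B$ sending $J$ into $\pi B$.

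We claim that
$$J=\pi P+J^2.\tag{4.2}$$
Put $\bar P=P/\pi P$. The claim says that $\operatorname{Tor}_1^{\bar P}(D,D)=0$.

Take a presentation $0\to\Omega\to F\to D\to0$ over $\mathbb F_2H$ with $F$ free. In this paragraph, unmarked tensor products are over $\mathbb F_2H$. The map $\mathbb F_2H\to\bar P$ is a ring epimorphism, so $\bar P\otimes D=D$. Hence $\bar P\otimes\Omega$ maps onto the kernel $\Omega'$ of $\bar P\otimes F\to D$. In the sequence
$$D\otimes\Omega\to D\otimes_{\bar P}\Omega'\to D\otimes F$$
the first map is onto. The composite is injective by Theorem 1.2(2). So the second map is injective, which proves (4.2).

By induction, $J^m=\pi^mP+J^{m+1}$. Thus multiplication by $\pi^m$ maps $D$ onto $J^m/J^{m+1}$. Its composite with the map to $\pi^mB/\pi^{m+1}B$ is injective. Consequently $P/J^m$ embeds in $B/\pi^mB$ for every $m$. The ring $O=\varprojlim P/J^m\subset B$ has all the required properties. $\square$

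**Corollary 4.3.** *Let $f\colon Y\to N$ be a map from a $2r$-manifold, of degree one modulo $2$. Let $\mu\colon\pi_1Y\to\{\pm1,\pm i\}$ be a homomorphism whose square is the orientation character. Let $g\in\pi_1Y$ act on $E$ by $\mu(g)f_*(g)$, and denote this local system by $E_\mu$. Then every isotropic subspace of $H^r(Y;E_\mu)$ has defect at least $|\chi(N)|$.*

*Proof:* The homomorphism $\mu f_*$ takes values in $O^\times$, and it is unitary because $i^*=i$. Modulo $\pi$ it reduces to $f_*$. Apply Lemma 3.1 and Corollary 2.3. $\square$

## 5. Nilpotent quotients

**Proposition 5.1.** *Let $X$ be an oriented $2r$-manifold with RTFN fundamental group. Let a finite elementary abelian $2$-group $T$ act effectively on $X$, and let $f\colon X\to N$ be $T$-invariant. Then $H^r(X;E)$ contains a $T$-invariant isotropic subspace of defect at most $b_r^{(2)}(X)$.*

*Proof:* Put $G_0=\pi_1X$. Let $G$ be the group of all lifts of elements of $T$ to the universal cover $\tilde X$, so that $G/G_0=T$. A lift of $f$ is equivariant with respect to a homomorphism $\varphi\colon G\to H$.

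*The coefficients.* Let $K\subset G_0$ be normal in $G$, with $Q=G_0/K$ torsion-free nilpotent. The group ring $E[Q]$ is a Noetherian domain. Let $E_K$ be its division ring of fractions, with the anti-involution extending $(eq)^*=e^*q^{-1}$. An element $g\in G_0$ acts on $E_K$ by left multiplication by $\varphi(g)\bar g$, where $\bar g$ is its image in $Q$. This action is unitary.

For $\gamma\in G$, let $\alpha_\gamma$ be the automorphism of $E_K$ that fixes $E$ and conjugates $Q$ by $\gamma$. On $G_0$-equivariant cochains of $\tilde X$ put
$$(\gamma c)(s)=\varphi(\gamma)\,\alpha_\gamma\big(c(\gamma^{-1}s)\big).$$
This defines a semilinear action of $G$ on $H^r(X;E_K)$. For $K=G_0$ we have $E_K=E$, and this is the usual action of $T$.

*The starting point.* Let $K_j$ consist of the elements of $G_0$ having a positive power in the $j$-th term of the lower central series. Since $G_0$ is RTFN, $\bigcap K_j=1$.

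For $Q=G_0/K_j$, let $F_Q$ be the division ring of fractions of $\mathbb Q[Q]$. Then $\dim H^r(X;F_Q)$ is the $r$-th $\ell^2$-Betti number of the $Q$-cover of $X$ (see [L]). These integers converge to $b_r^{(2)}(X)$ by the approximation theorem [S]. Fix $K=K_j$ with $j$ so large that equality holds. We claim that
$$\dim H^r(X;E_K)\le\dim H^r(X;F_Q)=b_r^{(2)}(X).\tag{5.2}$$

It suffices to show that a square matrix $C$ over $\mathbb Z[H\times Q]$ that is singular over $E_K$ is also singular over $F_Q$, where $H$ is sent to $1$. Clearing denominators gives a nonzero column $x$ over $E[Q]$ with $Cx=0$.

On columns supported in the finite support of $x$, this equation is a finite linear system with coefficients in $\mathbb ZH$. It has a nonzero solution over $E$. By Proposition 4.1 and Theorem 1.1, it still has a nonzero solution over $\mathbb Q$ after $H$ is sent to $1$. This solution lies in the kernel of $C$ over $\mathbb Q[Q]$, which proves (5.2).

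Thus the zero subspace of $H^r(X;E_K)$ is isotropic, $G$-invariant, and has defect at most $b_r^{(2)}(X)$.

*The descent.* Each $K_l/K_{l+1}$ is a finitely generated free abelian group on which $G$ acts through $T$. This action is diagonalizable over $\mathbb Q$. So the series from $K$ to $G_0$ can be refined by subgroups normal in $G$, in such a way that each step $K'\subset K''$ has $K''/K'$ infinite cyclic and central in $G_0/K'$.

Let $z$ generate $K''/K'$. The quotient of $E[G_0/K']$ by the central element $z-1$ is the domain $E[G_0/K'']$. Hence the order of divisibility by $z-1$ is a valuation, and it extends to $E_{K'}$. Its valuation ring has residue ring $E_{K''}$.

This valuation ring is preserved by $*$ and by every $\alpha_\gamma$, since these maps send $z$ to $z^{\pm1}$. So Lemma 3.1 turns a $G$-invariant isotropic subspace of $H^r(X;E_{K'})$ into a $G$-invariant isotropic subspace of $H^r(X;E_{K''})$ with the same defect. After finitely many steps we reach $H^r(X;E)$. $\square$

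*Note:* The subspace $L$ just constructed is the sum of its components $L_\eta\subset H^r(X;E)_\eta$, where $\eta$ runs over the characters of $T$. Therefore
$$b_r^{(2)}(X)\ \ge\ \sum_\eta\big(\dim H^r(X;E)_\eta-2\dim L_\eta\big).\tag{5.3}$$

## 6. Maps of odd degree

**Theorem 6.1.** *Let $f\colon M\to N$ be a map of odd degree between closed oriented $2r$-manifolds. Assume that*

1. *$N$ is aspherical, and $\pi_1N$ virtually embeds in a right-angled Artin group;*
2. *$\pi_1M$ has an RTFN normal subgroup whose quotient is an elementary abelian $2$-group.*

*Then $b_r^{(2)}(M)\ge|\chi(N)|$.*

*Proof:* The index of $f_*\pi_1M$ in $\pi_1N$ divides the degree. Lifting $f$ to the corresponding cover keeps the degree odd and does not decrease $|\chi(N)|$. So we may assume that $f_*$ is onto.

Now pass to a finite cover of $N$ whose group embeds in a right-angled Artin group, and to its pullback over $M$. This multiplies both sides of the inequality by the same number, and preserves the degree and condition (2). So we may assume that $N$ is as in Sections 2–5.

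Let $X\to M$ be the cover given by (2), with deck group $T$. For each character $\eta$ of $T$ we have $H^r(X;E)_\eta=H^r(M;E_\eta)$, and the two forms agree up to the factor $|T|$. By Corollary 4.3 with $\mu=\eta$, each of the $|T|$ terms in (5.3) is at least $|\chi(N)|$. Finally, $b_r^{(2)}(X)=|T|\,b_r^{(2)}(M)$. $\square$

**Corollary 6.2.** *Let $M$ and $N$ be closed oriented aspherical $2r$-manifolds. Assume that $\pi_1M$ embeds in a right-angled Coxeter or Artin group, and that $\pi_1N$ virtually does. If there is a map $M\to N$ of odd degree, then*
$$(-1)^r\chi(M)\ \ge\ (-1)^r\chi(N).$$

*Proof:* Condition (2) holds: in the Coxeter case, intersect $\pi_1M$ with the commutator subgroup. Now combine Theorems 6.1 and 1.2. $\square$

*Remark:* The hypothesis on $\pi_1M$ is not a virtual one. The proof needs every irreducible representation of $T$ to be congruent to the trivial one modulo $2$.

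## 7. Right-angled Coxeter groups and flag spheres

**Definition.** A *flag sphere* is a flag simplicial complex $\Delta$ that is an $\mathbb F_2$-homology sphere. If its dimension is $d-1$, we put
$$h_\Delta(t)=\sum_{\sigma\in\Delta}t^{|\sigma|}(1-t)^{d-|\sigma|}.$$
For $d=2r$, the *Charney–Davis number* is $\kappa(\Delta)=(-1)^rh_\Delta(-1)$.

The number $\kappa(\Delta)$ is the top entry of the $\gamma$-vector. The growth series of the right-angled Coxeter group $W_\Delta$ satisfies $1/W_\Delta(t)=h_\Delta(-t)/(1+t)^d$.

Let $V$ be the vertex set of $\Delta$, and put
$$R_\Delta=\{x\in[-1,1]^V:\ \{v:|x_v|<1\}\in\Delta\}.$$
This is an orientable aspherical manifold of dimension $d$. Its fundamental group is the commutator subgroup of $W_\Delta$, and
$$\chi(R_\Delta)=2^{|V|-d}h_\Delta(-1)$$
(see [Ch, §§1–2]). The group $\{\pm1\}^V$ acts on $R_\Delta$, and each change of a single sign reverses the orientation.

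**Definition.** A simplicial map between flag spheres of the same dimension has *odd degree* if an odd number of facets are mapped onto some (equivalently, each) facet of the target. The map may collapse simplices.

**Theorem 7.1.** *If $f\colon\Delta\to\Delta'$ is a simplicial map of odd degree between flag spheres of dimension $2r-1$, then $\kappa(\Delta)\ge\kappa(\Delta')$.*

We first fix notation. Let $V'$ be the vertex set of $\Delta'$, and put $N=R_{\Delta'}$. Define $R_f\colon R_\Delta\to N$ by
$$R_f(x)_w=\prod_{f(v)=w}x_v .$$
Let $T$ consist of the sign changes that are even on every fibre of $f$. Then $|T|=2^{|V|-|V'|}$, the group $T$ preserves the orientation, and $R_f$ is $T$-invariant. Put $Y=R_\Delta/T$.

Take a point of $N$ in the interior of a top cube of type $\sigma'$, with no zero coordinates. Its preimages in $Y$ correspond to the facets of $\Delta$ mapped onto $\sigma'$, and the map is a local homeomorphism at each of them. So $Y\to N$ has degree one modulo $2$.

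When $f$ collapses an edge, $T$ does not act freely, and its characters need not define local systems on $Y$. A real blow-up repairs this.

**Lemma 7.2.** *For each character $\eta$ of $T$, there are a $2r$-manifold $Y^\sharp$, a map $Y^\sharp\to N$ and a homomorphism $\mu$, all as in Corollary 4.3, such that $H^r(Y^\sharp;E_\mu)\cong H^r(R_\Delta;E)_\eta$. This isomorphism preserves the forms up to a nonzero rational factor.*

*Proof:* Write $\eta$ as the product of the signs over some subset $U\subset V$. For $w\in V'$, let $a_w$ and $b_w$ be the products of the $x_v$ over $f^{-1}(w)\cap U$ and over $f^{-1}(w)\setminus U$, respectively.

An element of $T$ multiplies $a_w$ and $b_w$ by a common sign $\eta_w$, and $\eta=\prod_w\eta_w$. So $\zeta_w=(a_w+ib_w)^2$ is a complex-valued function on $Y$. Let $Y^\circ\subset Y$ be the set where no $\zeta_w$ vanishes. Define
$$Y^\sharp=\{(y,(\ell_w))\in Y\times(\mathbb{RP}^1)^{V'}:\ \zeta_w(y)\in\ell_w\text{ for all }w\},$$
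where each $\ell_w$ is a real line in $\mathbb C$. This space is compact and semialgebraic, hence triangulable. The projection $p\colon Y^\sharp\to Y$ is a homeomorphism over $Y^\circ$. Its other fibres are products of circles $\mathbb{RP}^1$.

*Local structure.* Let $x\in R_\Delta$ and $\sigma=\{v:x_v=0\}$. Near $x$, the space $R_\Delta$ is the product of $\mathbb R^\sigma$ with an $\mathbb F_2$-homology manifold. The stabilizer of $x$ consists of the sign changes on $\sigma$ that are even on each $\sigma_w=\sigma\cap f^{-1}(w)$.

For $j\ge1$, the quotient of $\mathbb R^j$ by even sign changes is the double of an orthant. It is homeomorphic to $\mathbb R\times\mathbb R^{j-1}$, with coordinates $\prod x_v$ and the differences $|x_v|-|x_{v_0}|$.

The function $\zeta_w$ vanishes at $x$ exactly when $\sigma_w$ meets both $U$ and its complement. In that case, apply the preceding description to each of the two parts of $\sigma_w$. The factor of $Y$ belonging to $w$ becomes $(\mathbb R^2/\pm1)\times\mathbb R^{|\sigma_w|-2}$, with $(a_w,b_w)$ as coordinates on $\mathbb R^2$.

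Thus $Y$ is locally the product of $\mathbb C^m$ with an $\mathbb F_2$-homology manifold, and the vanishing $\zeta_w$ are the coordinates on $\mathbb C^m$. Passing to $Y^\sharp$ replaces each factor $\mathbb C$ by an open Möbius band. So $Y^\sharp$ is a manifold, and $Y^\sharp\to N$ has degree one modulo $2$.

*The local system.* Let $\mu$ send a loop in $Y^\sharp$ to $i^k$, where $k$ is the sum of the degrees of its projections to the circles $\mathbb{RP}^1$.

Over $Y^\circ$, the line $\ell_w$ is oriented by $\zeta_w$, and this orientation flips across the hypersurface $\zeta_w=0$. So does the orientation pulled back from $Y$. Hence $\mu^2$ is the orientation character of $Y^\sharp$.

Now take a loop in $Y^\circ$ along which $\zeta_w$ winds $k_w$ times. It goes $2k_w$ times around the $w$-th circle, and it changes $a_w+ib_w$ by the sign $(-1)^{k_w}$. So on $Y^\circ$ the system $\mu$ is the sign system defined by $\eta$.

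*Cohomology.* On a fibre of $p$ outside $Y^\circ$, the system $E_\mu$ has monodromy $i^{\pm1}$ around each circle. Since $1-i$ is invertible in $E$, these fibres are acyclic. Therefore $H^*(Y^\sharp;E_\mu)=H_c^*(Y^\circ;E_\eta)$.

On the other side, $H^*(R_\Delta;E)_\eta$ is the cohomology of $Y$ with coefficients in the $\eta$-part of the direct image of $E$. This sheaf is $E_\eta$ over $Y^\circ$. It vanishes elsewhere, because $\eta$ is nontrivial on the stabilizers there. So this cohomology also equals $H_c^*(Y^\circ;E_\eta)$.

Both forms are nonzero rational multiples of the cup product form on $H^r_c(Y^\circ;E_\eta)$. $\square$

*Proof of Theorem 7.1:* Apply (5.3) to $X=R_\Delta$. By Lemma 7.2 and Corollary 4.3, each of its $|T|$ terms is at least $|\chi(N)|$. With Theorem 1.2 this gives
$$2^{|V|-2r}\kappa(\Delta)=b_r^{(2)}(R_\Delta)\ \ge\ 2^{|V|-|V'|}\cdot2^{|V'|-2r}\kappa(\Delta').\qquad\square$$

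**Corollary 7.3.** *If an odd-dimensional flag sphere $\Delta$ is a geometric subdivision of a flag sphere $\Delta'$, then $\kappa(\Delta)\ge\kappa(\Delta')$.*

*Proof:* Send each vertex to a vertex of its carrier. This map has odd degree by Sperner's lemma. $\square$

This is the top-degree case of the monotonicity conjecture of Postnikov, Reiner and Williams [PRW, §14].

**Corollary 7.4.** *Let $f\colon\Delta\to\Delta'$ be a simplicial map of odd degree between flag spheres of any dimension $d-1$. If $f$ is injective on every simplex, then $|h_\Delta(t)|\ge|h_{\Delta'}(t)|$ whenever $|t|=1$.*

*Proof:* Expand the face polynomial at $-1/2$. Links of even dimension contribute nothing, by the Dehn–Sommerville relations. For $0\le\theta\le\pi$ this gives
$$|h_\Delta(e^{i\theta})|=\sum_{d-|\sigma|\ \text{even}}\kappa(\mathrm{Lk}_\sigma)\cos^{|\sigma|}(\theta/2)\,\sin^{d-|\sigma|}(\theta/2),$$
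and all terms are nonnegative.

Fix a face $\sigma'$ of $\Delta'$ and a facet containing it. Sort the facets of $\Delta$ over that facet according to their face over $\sigma'$. Their total number is odd, so for some $\sigma$ over $\sigma'$ the map $\mathrm{Lk}_\sigma\to\mathrm{Lk}_{\sigma'}$ has odd degree. Apply Theorem 7.1 to these maps, and compare the two sums term by term. $\square$

## 8. An Example

Let $\Delta$ be the flag $7$-sphere of [G1, §7], the nerve of the normal closure of a parabolic subgroup. Its $h$-vector is
$$(1,\ 2392,\ 20188,\ 70504,\ 107590,\ 70504,\ 20188,\ 2392,\ 1),$$
so $\kappa(\Delta)=2176$.

Let $\Delta'$ be the join of four cycles of length $11$. Then $h_{\Delta'}(t)=(1+9t+t^2)^4$. Its $h$-vector begins with $(1,36,490,3024,7539)$, and $\kappa(\Delta')=7^4=2401$.

The sphere $\Delta$ is much the larger of the two. It has $2400$ vertices against $44$, and $293760$ facets against $14641$. Its $h$-vector and its $g$-vector dominate those of $\Delta'$. Nevertheless, by Theorem 7.1, every simplicial map $\Delta\to\Delta'$ has even degree.
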